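\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}

\title{Realizing $\Out(F_n)$ on bundles of doubled handlebodies}
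\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $M_n$ the connected sum of $n$ copies of $S^1\times S^2$, results of Laudenbach and Brendle--Broaddus--Putman show that the mapping class group of $M_n$ is a split extension of $\Out(F_n)$ by a finite group. We solve the corresponding Nielsen realization problem at the level of classifying spaces: the map $B\Diff(M_n)\to B\Out(F_n)$ has a section if and only if $n\le 4$. For $n\geq 5$ there is no section, even a topological one, over any finite index subgroup or any term of the Johnson filtration. We find the exact threshold in every dimension $d\ge3$. It is $d\ge n-1$ for doubled handlebodies and $d\ge n$ for handlebodies. As an application, every fibration with fiber a graph of rank $n\geq 3$ is equivalent to a smooth bundle of $n$-dimensional handlebodies, whatever the dimension of the base.
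\end{abstract}

\section{Introduction}

The generalized Nielsen realization problem asks which groups of mapping classes of a manifold $W$ lift to groups of homeomorphisms or diffeomorphisms, see \cite{MT} for a survey. For closed surfaces of large genus, Morita showed that no finite index subgroup of the mapping class group lifts to diffeomorphisms \cite{Mor}, and Markovic showed that the whole group does not lift to homeomorphisms \cite{Mar}.

An action of a group $G$ on $W$ gives a $W$-bundle over the classifying space $BG$. The homotopy theoretic form of the problem asks only for such a bundle with the prescribed monodromy. For a closed hyperbolic surface the bundle always exists, because the components of the diffeomorphism group are contractible \cite{EE}. For reducible $3$-manifolds this argument is not available.

The basic example is the doubled handlebody $M_n=\#_n\,S^1\times S^2$. Laudenbach proved that $\Map(M_n)=\pi_0\Diff^+(M_n)$ surjects onto $\Out(F_n)$ with finite kernel \cite{Lau}, and Brendle--Broaddus--Putman proved that this surjection splits \cite{BBP}. In this paper we determine when a splitting exists at the level of bundles. We work in all dimensions $d\geq 3$, with the \emph{handlebody} $V_n^d$ and the \emph{doubled handlebody} $M_n^d$ given by
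\[
V_n^d=\natural_n\,S^1\times D^{d-1},\qquad M_n^d=\#_n\,S^1\times S^{d-1}=\partial V_n^{d+1}.
\]

Let $W$ be one of these manifolds, and identify $\pi_1(W)$ with $F_n$. A \emph{coherent realization} of a subgroup $G\le\Out(F_n)$ on $W$ is a fiber bundle over $BG$ with fiber $W$ whose monodromy $G\to\Out(\pi_1(W))$ is the inclusion. Equivalently, it is a lift of $BG\to B\Out(F_n)$ to $B\Homeo(W)$, up to homotopy. It is \emph{smooth} if it has structure group $\Diff(W)$. Our main result is the following.

\begin{theorem}\label{thm:double}
For $n\ge2$ and $d\ge3$, the following are equivalent.
\begin{enumerate}
\item The map $B\Diff(M_n^d)\to B\Out(F_n)$ has a section up to homotopy.
\item Some finite index subgroup of $\Out(F_n)$ has a coherent realization on $M_n^d$.
\item $d\ge n-1$.
\end{enumerate}
Further, $B\Diff^+(M_n^d)\to B\Out(F_n)$ has a section up to homotopy if and only if $d\ge n$.
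\end{theorem}

Thus for the $3$-manifold $M_n$ the answer changes between $n=4$ and $n=5$. Handlebodies need exactly one more dimension.

\begin{theorem}\label{thm:handlebody}
For $n\ge2$ and $d\ge3$, the following are equivalent.
\begin{enumerate}
\item The map $B\Diff(V_n^d)\to B\Out(F_n)$ has a section up to homotopy.
\item Some finite index subgroup of $\Out(F_n)$ has a coherent realization on $V_n^d$.
\item $d\ge n$.
\end{enumerate}
Further, $B\Diff^+(V_n^d)\to B\Out(F_n)$ has a section up to homotopy if and only if $d\ge n+1$.
\end{theorem}

The closest earlier result is due to Hensel, who showed that the mapping class group of $V_n^3$ does not split over any finite index subgroup of $\Out(F_n)$ when $n\ge4$, and left the case $n=3$ open \cite{Hen}. His theorem amounts to the implication $(2)\Rightarrow(3)$ of Theorem \ref{thm:handlebody} for $d=3$, see Subsection \ref{subsec:apps}. An obstruction of that kind cannot apply to $M_n$, whose mapping class group does split. Earlier work on realization for $M_n$ concerns finite groups. Zimmermann bounded the orders of finite groups acting on $M_n$ faithfully on $\pi_1$, which rules out an action of the whole of $\Out(F_n)$ for large $n$ \cite{Zim}. Chen--Tshishiku treated groups of sphere twists \cite{CT}, see also \cite{BT}. These results say nothing about torsion-free subgroups of finite index.

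The same thresholds hold for many subgroups of infinite index. Fix a basis $x_1,\dots,x_n$ of $F_n$. The \emph{basis-conjugating subgroup} of $\Out(F_n)$ consists of the elements fixing the conjugacy class of every $x_i$. For $w\in\langle x_1,x_2\rangle$, let $T_w$ be the automorphism sending $x_3$ to $wx_3$ and fixing the other generators.

\begin{theorem}\label{thm:subgroups}
Let $n,d\ge3$. Suppose $G\le\Out(F_n)$ contains either
\begin{enumerate}
\item a finite index subgroup of the basis-conjugating subgroup, or
\item the normal closure of the class of $T_w$ for some $w\ne1$.
\end{enumerate}
Then $G$ has a coherent realization on $M_n^d$ if and only if $d\ge n-1$, and on $V_n^d$ if and only if $d\ge n$.
\end{theorem}

Taking $w$ deep in the lower central series shows that this applies to the Torelli group and to every term of the Johnson filtration.

We note two applications. First, when $n\ge d+2$ none of these groups can be realized by homeomorphisms of $M_n^d$ (Corollary \ref{cor:actions}). Second, the fiber smoothing problem asks when a fibration is equivalent to a bundle of manifolds, see \cite{CG} and \cite{DWW}. The general theory is stable, in that the dimension of the fiber is allowed to grow with that of the base. For graphs of rank $n\geq 3$ we show that fibers of dimension $n$ always suffice (Corollary \ref{cor:smoothing}).

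Our bundles are built from the Abel--Jacobi map of a metric graph, which places the graph in a flat $n$-torus \cite{KS}\cite{BF}. We rescale this map and develop it into hyperbolic space, obtaining a Schottky group that depends naturally on the graph. The idea of developing a rescaled Euclidean path into hyperbolic space, where it becomes nearly geodesic, appears in work of Hambly--Lyons \cite{HL}. Our obstruction is a large scale application of the Borsuk--Ulam theorem, in the spirit of the van Kampen obstruction of Bestvina--Kapovich--Kleiner \cite{BKK}. We apply it to pairs of distant points in a varying family of Cayley trees.

\vskip 10pt
\noindent\textbf{Outline}: Section \ref{sec:background} collects what we need about Kleinian groups and Outer space. In Section \ref{sec:bundle} we construct the bundles. In Section \ref{sec:spheres} we build families of bases of a free group parametrized by spheres, and in Section \ref{sec:obstruction} we use them to obstruct coherent realizations. Finally, in Section \ref{sec:proofs} we prove the three theorems above, derive the applications, and list some questions.

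\tableofcontents

\section{Background}\label{sec:background}

Throughout, $F=F_n$ with $n\geq 2$, and we identify $F$ with the group of inner automorphisms in $\Aut(F)$. For $G\le\Out(F)$ we write $\widehat G$ for its preimage in $\Aut(F)$.

\subsection{Kleinian manifolds}

Let $\overline{\HH}^d=\HH^d\cup S^{d-1}$, and fix a point $o\in\HH^d$. A representation $\rho:F\to\Isom(\HH^d)$ is \emph{convex cocompact} if the orbit map $f\mapsto\rho(f)o$ is a quasi-isometric embedding. In this case the limit set $\Lambda_\rho\subset S^{d-1}$ is a copy of $\partial F$, and we let
\[
N_\rho=(\overline{\HH}^d\setminus\Lambda_\rho)/\rho(F).
\]
We will verify convex cocompactness using the following form of the local-to-global principle, see \cite[Chapter 5]{GH}.

\begin{fact}\label{fact:local}
For every $C$ there is a $C'$ with the following property. Suppose that $y_0,\dots,y_k\in\HH^d$ satisfy $\dist(y_i,y_{i+1})\ge C'$ for all $i$, and that all the Gromov products $(y_{i-1}\cdot y_{i+1})_{y_i}$ are at most $C$. Then $\dist(y_0,y_k)\ge k$.
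\end{fact}

The next lemma is a standard stability statement, going back to Marden in dimension three \cite{Mrd}. We recall the argument, as we need it for families.

\begin{lemma}\label{lem:stability}
The set $\mathcal C$ of convex cocompact representations is open in $\Hom(F,\Isom(\HH^d))$. Over each component of $\mathcal C$, the spaces $N_\rho$ form a smooth bundle of compact manifolds with boundary.
\end{lemma}
\begin{proof}
Local quasi-geodesics are quasi-geodesics, so $\mathcal C$ is open and the quasi-isometry constants are locally uniform. By the Morse lemma, the orbit maps extend to a continuous map $\mathcal C\times(F\cup\partial F)\to\overline\HH^d$. Thus $\mathcal U=\{(\rho,y)\mid y\notin\Lambda_\rho\}$ is open in $\mathcal C\times\overline\HH^d$.

Suppose $(\rho_k,y_k)\to(\rho,y)$ in $\mathcal U$ and $f_k\to\infty$ in $F$. After passing to a subsequence, $\rho_k(f_k)^{\pm1}o$ converge to points $\zeta^\pm\in\Lambda_\rho$. As $y\ne\zeta^-$, we get $\rho_k(f_k)y_k\to\zeta^+$. Hence $F$ acts properly on $\mathcal U$, and it acts freely since it is torsion-free.

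Let $D_\rho\subset\overline\HH^d$ be the Dirichlet domain centered at $o$, including its points at infinity. It meets every orbit in $\overline\HH^d\setminus\Lambda_\rho$. It misses $\Lambda_\rho$, because the ray from $o$ to a limit point stays at bounded distance from the orbit of $o$. Since $\{(\rho,y)\mid y\in D_\rho\}$ is closed in $\mathcal C\times\overline\HH^d$, the map $\mathcal U/F\to\mathcal C$ is proper. Both this map and its restriction to the boundary are submersions, so Ehresmann's theorem applies.
\end{proof}

A \emph{classical Schottky group} on $S^\nu$, $\nu\geq 2$, is generated by $n$ orientation preserving M\"obius transformations which pair $2n$ disjoint closed round balls, each sending the exterior of one ball onto the interior of its partner. Such a group is convex cocompact, and $N_\rho\cong V_n^{\nu+1}$. Writing $\Omega=S^\nu\setminus\Lambda_\rho$, we have $\Omega/F\cong M_n^\nu$. We identify $\Lambda_\rho$ with $\partial F$, give $S^\nu$ the round metric, and fix a point $y_0$ outside the $2n$ balls.

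\begin{fact}\label{fact:schottky}
Let $F$ act on $S^\nu$ as a classical Schottky group. Fix $\epsilon>0$ and a compact set $\Omega_0\subset\Omega$.
\begin{enumerate}
\item[(a)] If $f_k\to\zeta\in\partial F$, then $f_k\Omega_0\to\zeta$. In particular $\diam(f\Omega_0)<\epsilon$ for all but finitely many $f\in F$.
\item[(b)] For all but finitely many $f\in F$, every $y\in S^\nu$ satisfies either $\dist(y,fy_0)<\epsilon$ or $\dist(f^{-1}y,f^{-1}y_0)<\epsilon$.
\end{enumerate}
\end{fact}

Both parts follow from the usual system of nested balls $B(f)$, $f\neq 1$. The ball $B(f)$ contains $fy_0$, its diameter tends to $0$ as $f\to\infty$, and $f^{-1}$ sends its complement into $B(f^{-1})$.

\subsection{The spine of Outer space}

Let $X$ be the spine of reduced Outer space \cite{CV}. This is a contractible locally finite simplicial complex on which $\Out(F)$ acts with finitely many orbits of simplices. Its points are marked metric graphs without separating edges, and it contains the rose with equal edge lengths.

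For each closed simplex $\sigma$ of $X$ there is a single marked graph $\Gamma$, without separating edges, so that the points $x\in\sigma$ are given by length functions $\ell_x\ge0$ on the edges of $\Gamma$. These depend continuously on $x$. The edges of length zero form a forest, which one collapses to obtain the metric graph $x$. We write $T_x$ for the universal cover of this metric graph. For $\phi\in\Aut(F)$ there is a unique $\phi$-equivariant isometry $T_x\to T_{\phi x}$.

\section{Constructing the bundles}\label{sec:bundle}

The goal of this section is to prove the following.

\begin{proposition}\label{prop:existence}
If $d\ge\max(n,3)$, then $\Out(F)$ has a smooth coherent realization on $V_n^d$. If $d>n$, the bundle can be chosen to be oriented.
\end{proposition}

\subsection{Edge vectors}

Fix a marked graph $\Gamma$ and a length function $\ell=\ell_x$ as above. The marking identifies $H=H_1(F;\R)$ with the space of real $1$-cycles in $\Gamma$. We write $\bar e$ for the reverse of an oriented edge $e$, and $a(e)=-a(\bar e)$ for the coefficient of $e$ in a cycle $a$. Summing over unoriented edges, let
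\[
Q_x(a,b)=\sum_e\ell(e)\,a(e)\,b(e).
\]
This form is positive definite, as no nonzero cycle is supported in a forest. For each oriented edge $e$, define $\xi_e\in H$ by
\[
Q_x(\xi_e,a)=a(e)\quad\text{for all }a\in H.
\]
Then $\xi_{\bar e}=-\xi_e$, the vector $\xi_e$ depends continuously on $x$, and $\xi_e\ne0$ because $e$ does not separate. The vectors $\ell(e)\xi_e$ are the edge vectors of the Abel--Jacobi map. The next lemma says that this map never turns through more than a right angle, even across a collapsed forest.

\begin{lemma}\label{lem:angles}
Let $e_0e_1\cdots e_k$ be a reduced edge path in $\Gamma$ with $\ell(e_i)=0$ for $0<i<k$. Then $Q_x(\xi_{e_0},\xi_{e_k})\ge0$.
\end{lemma}
\begin{proof}
Write $e=e_0$, $e'=e_k$ and $a=\xi_e$. We must show that $a(e')\ge0$, and we may assume $e'\ne e$. Let $\Phi$ be the forest consisting of the vertices and the edges of length zero, and let $\eta=e_1\cdots e_{k-1}$, a reduced path in $\Phi$. If $e'=\bar e$, then $\eta$ would be closed and hence trivial, and the original path would not be reduced. Thus $e'\ne\bar e$. Also, $\eta$ does not cross $e$ in either direction. This is clear if $\ell(e)>0$, and otherwise it holds because $e\eta$ is a reduced path in a forest.

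Suppose $a(e')<0$. As $a$ is a cycle, there is an embedded oriented circuit $c$ containing $\bar e'$ such that $a$ is positive on every edge of $c$. Some edge of $c$ has positive length, so $c(e)=Q_x(a,c)>0$. Thus $c$ contains $e$. Let $\pi$ be the arc of $c$ which starts at the terminal vertex of $e$ and ends with the edge $\bar e'$. It has the same endpoints as $\eta$, and the cycle $\pi-\eta$ has coefficient $0$ on $e$. Hence
\[
0=Q_x(a,\pi-\eta)=\sum_{e''\in\pi}\ell(e'')\,a(e''),
\]
so $\pi$ lies in $\Phi$. Reduced paths in a forest are determined by their endpoints, so $\pi=\eta$. Then $\eta$ ends with $\bar e'$, which contradicts the assumption that $\eta e'$ is reduced.
\end{proof}

\subsection{Developing graphs into hyperbolic space}

Fix $d\ge\max(n,3)$. Extend $Q_x$ to $H'=H\oplus\R^{d-n}$ using the standard form on the second summand. We let $\phi\in\Aut(F)$ act on $H$ by the induced map $\phi_*$, and on $\R^{d-n}$ by multiplying the first coordinate by $\det\phi_*$. If $d>n$, this action preserves the orientation of $H'$. Consider the hyperboloid
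\[
Y_x=\{(a,t)\in H'\oplus\R\mid Q_x(a,a)-t^2=-1,\ t>0\}
\]
with base point $o=(0,1)$. For a unit vector $\xi\in H'$ and $\theta\ge0$, the translation of length $\theta$ along the geodesic through $o$ in the direction $\xi$ is
\begin{equation}\label{eq:boost}
\tau(\theta\xi)(a,t)=\Big(a+\big((\cosh\theta-1)Q_x(a,\xi)+t\sinh\theta\big)\xi,\ \ t\cosh\theta+Q_x(a,\xi)\sinh\theta\Big).
\end{equation}

Fix a scale $\lambda>0$. To an oriented edge $e$ of $\Gamma$, and to each of its lifts, we assign the isometry $\tau_e=\tau(\lambda\ell(e)\xi_e)$. Note that $\tau_{\bar e}=\tau_e^{-1}$, and that $\tau_e$ is trivial when $\ell(e)=0$. Take a copy $\{v\}\times Y_x$ of the hyperboloid for each vertex $v$ of $T_x$. For each edge $e$ from $v$ to $v'$, identify $(v',y)$ with $(v,\tau_ey)$. Call the resulting space $\HH_x$.

As $T_x$ is a tree, every vertex $v$ gives an isometry $\HH_x\cong Y_x$, which we call the \emph{chart at $v$}. The action of $F$ on $T_x$ induces an isometric action $\rho_x$ on $\HH_x$. The map $D(v)=(v,o)$ is equivariant. If $e_1\cdots e_k$ is a path from $v$ to $v'$, then in the chart at $v$ we have
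\[
D(v')=\tau_{e_1}\cdots\tau_{e_k}o.
\]
Nothing changes if we use the universal cover of $\Gamma$ in place of $T_x$, since the collapsed edges carry the trivial isometry.

\begin{lemma}\label{lem:cc}
For all sufficiently large $\lambda$, the action $\rho_x$ is convex cocompact for every $x\in X$.
\end{lemma}
\begin{proof}
If not, there are $x_k\in X$ and $\lambda_k\to\infty$ for which the action is not convex cocompact. This property does not depend on the marking, so we may assume that the $x_k$ lie in one closed simplex, with graph $\Gamma$, and converge to a point $x$. We may also assume that $\lambda_k\ell_{x_k}(e)$ has a limit $t_e\in[0,\infty]$ for every edge $e$. Call $e$ \emph{long} if $t_e=\infty$ and \emph{short} otherwise. Short edges have $\ell_x(e)=0$, so they form a forest. In particular, there is a bound on the number of consecutive short edges in a reduced path.

Consider a reduced path $e\,e_1\cdots e_j\,e'$ with $e,e'$ long and $e_1,\dots,e_j$ short, where $j\ge0$. Working at the limit $x$, let $\xi$ and $\xi'$ be the unit vectors in the directions of $\xi_e$ and $\xi_{e'}$. We claim that the null vectors
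\[
\zeta^-=(-\xi,1),\qquad\zeta^+=\tau(t_{e_1}\xi_{e_1})\cdots\tau(t_{e_j}\xi_{e_j})(\xi',1)
\]
define distinct points at infinity. By Lemma \ref{lem:angles}, the vectors $\xi,\xi_{e_1},\dots,\xi_{e_j},\xi'$ have pairwise nonnegative inner products. Let $P\subset H'$ be the convex cone they span. By \eqref{eq:boost}, each $\tau(t_{e_i}\xi_{e_i})$ maps $P\times[0,\infty)$ into itself. Thus the $H'$-component of $\zeta^+$ has nonnegative inner product with $\xi$. For $\zeta^-$ this inner product is negative, proving the claim.

Now take any reduced path in the universal cover of $\Gamma$. Using the data $(x_k,\lambda_k)$, let $y_0,y_1,\dots$ be the $D$-images of the initial vertices of its long edges. Suppose $y_{i-1}$ and $y_i$ correspond to long edges $e$ and $e'$ as above, and work in the chart at the terminal vertex of $e$. As $k\to\infty$, the point $y_i$ stays bounded, while $y_{i-1}\to\zeta^-$ and $y_{i+1}\to\zeta^+$. Hence $(y_{i-1}\cdot y_{i+1})_{y_i}$ stays bounded and the distances between consecutive points tend to infinity.

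Only finitely many paths in $\Gamma$ occur as the segment from $y_{i-1}$ to $y_{i+1}$. Thus for all large $k$, Fact \ref{fact:local} applies to every reduced path at once. Long edges occur with bounded gaps, so $D$ is a quasi-isometric embedding for the combinatorial metric on the tree. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:existence}]
Fix $\lambda$ as in Lemma \ref{lem:cc}. Over a closed simplex of $X$, the chart at a vertex and a continuous choice of $Q_x$-orthonormal basis identify each $\HH_x$ with $\HH^d$. Two such identifications differ by a continuous map to $\Isom(\HH^d)$. Thus the spaces $\HH_x$ form a bundle over $X$ with structure group $\Isom(\HH^d)$, and in local trivializations $\rho_x$ depends continuously on $x$. By Lemma \ref{lem:stability}, the manifolds $N_{\rho_x}$ form a bundle $N\to X$ whose structure group is the diffeomorphism group of the fiber.

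At a rose with equal edge lengths, the petals act by translations of equal length along $n$ orthogonal geodesics through $o$. This length is proportional to $\lambda$. After increasing $\lambda$, they generate a classical Schottky group. As $X$ is connected, the fiber of $N$ is $V_n^d$.

For $\phi\in\Aut(F)$, the action of $\phi$ on $H'$ carries $Q_x$ to $Q_{\phi x}$, and it matches the vectors $\xi_e$ of edges which correspond under $T_x\to T_{\phi x}$. We obtain $\phi$-equivariant isometries $\HH_x\to\HH_{\phi x}$. These define an action of $\Aut(F)$ on the bundle of hyperbolic spaces, in which $F$ acts on each fiber by $\rho_x$. Hence $\Out(F)$ acts on $N$ by bundle maps, and the class of $\phi$ induces the class of $\phi$ on the fundamental groups of the fibers.

Let $\mathcal E=E\Out(F)$. Since $X$ is contractible, the bundle
\[
(N\times\mathcal E)/\Out(F)\longrightarrow(X\times\mathcal E)/\Out(F)\simeq B\Out(F)
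\]
is a smooth coherent realization. The isometries $\tau_e$ preserve orientation, so an orientation of $H'$ orients all the fibers of $N$. If $d>n$, this orientation is invariant.
\end{proof}

\section{Spheres of bases}\label{sec:spheres}

This section concerns only free groups. We produce an $(m-1)$-sphere of pointed Cayley trees of a free group of rank $m$, in which antipodal parameters give the same tree but distant points.

\subsection{Triangular automorphisms}

Let $R_m$ be the free group on $c_1,\dots,c_m$. Let $U_m\le\Aut(R_m)$ be the group of automorphisms of the form
\[
c_1\mapsto c_1,\qquad c_k\mapsto y_k^{-1}c_ky_k\quad\text{with }y_k\in R_{k-1}\text{ for }2\le k\le m.
\]
This is the upper triangular McCool group, see \cite{CPVW}. The elements $y_k=y_k(u)$ are determined by $u\in U_m$, and they satisfy
\begin{equation}\label{eq:product}
y_k(uu')=y_k(u)\,u(y_k(u')).
\end{equation}
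Let $\Pi_m=R_m\rtimes U_m$, with product $(p,u)(p',u')=(p\,u(p'),uu')$. By \eqref{eq:product} we may identify
\[
U_{m+1}=\Pi_m,
\]
where $(y,u)$ acts by $u$ on $R_m$ and sends $c_{m+1}$ to $y^{-1}c_{m+1}y$. By induction, $U_m$ is generated by the \emph{elementary} automorphisms, which have $y_k=c_i$ for one pair $i<k$ and all other $y_j$ trivial. We fix left invariant word metrics on all of these groups.

For $u\in U_m$, let
\[
\delta_u(p,q)=|u^{-1}(p^{-1}q)|
\]
be the word metric on $R_m$ given by the basis $u(c_1),\dots,u(c_m)$. If $u$ and $u'$ are at distance at most $L$, then $\delta_u$ and $\delta_{u'}$ are bi-Lipschitz equivalent, with constant depending only on $L$ and $m$. We also have
\[
(p,u)^{-1}(p',u')=(u^{-1}(p^{-1}p'),u^{-1}u').
\]
Thus a bound on the distance from $(p,u)$ to $(p',u')$ is equivalent to a bound on both $\delta_u(p,p')$ and the distance from $u$ to $u'$.

\begin{definition}
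A function from a topological space to a metric space is \emph{$L$-continuous} if every point has a neighborhood whose image has diameter at most $L$.
\end{definition}

If a function is $L$-continuous on each member of a finite closed cover, then it is $2L$-continuous. If its domain is a compact polyhedron, an $L$-continuous function sends each closed simplex of a sufficiently fine triangulation to a set of diameter at most $L$.

\begin{lemma}\label{lem:extension}
Let $Z$ be a compact polyhedron and $A$ a subpolyhedron. Suppose $u:Z\to U_m$ is $L$-continuous, and $p:A\to R_m$ is such that $(p,u):A\to\Pi_m$ is $L$-continuous. Then $p$ extends over $Z$ so that $(p,u)$ is $L'$-continuous, where $L'$ depends only on $L$, $m$ and $\dim Z$.
\end{lemma}
\begin{proof}
Triangulate $(Z,A)$ so that the $u$-image of each closed simplex has diameter at most $L$. Define $p$ arbitrarily on the vertices outside $A$, and proceed by induction on skeleta.

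Let $\sigma$ be a simplex not in $A$ with $p$ already defined on $\partial\sigma$. Pick $z_0\in\sigma$, and let $T$ be the Cayley tree with metric $\delta_{u(z_0)}$. The function $p:\partial\sigma\to T$ is $L_1$-continuous, where $L_1$ depends only on $L$, $m$ and $\dim\sigma$. Subdivide $\partial\sigma$ finely, and map each small simplex into the convex hull of the $p$-images of its vertices. This gives a continuous map $\partial\sigma\to T$ within distance $L_1$ of $p$. As $T$ is contractible, this map extends over $\sigma$. On the interior of $\sigma$, define $p$ by rounding the extension to a nearest vertex. Then $p:\sigma\to T$ is $(2L_1+2)$-continuous.

The metrics $\delta_{u(z)}$ for $z\in\sigma$ are uniformly bi-Lipschitz to $\delta_{u(z_0)}$. Hence $(p,u)$ is $L_2$-continuous on $\sigma$, and so $2L_2$-continuous on the union of $A$ and the next skeleton, where $L_2$ again depends only on $L$, $m$ and $\dim\sigma$.
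\end{proof}

\subsection{Separating antipodal points}

The essential feature of the next proposition is that $L$ does not depend on $r$.

\begin{proposition}\label{prop:spheres}
For every $m\ge1$ there is an $L$ so that for every integer $r\ge1$, there is an $L$-continuous function $(p,u):S^{m-1}\to\Pi_m$ with
\[
u(-z)=u(z)\quad\text{and}\quad\delta_{u(z)}(p(z),p(-z))\ge r\qquad\text{for all }z\in S^{m-1}.
\]
\end{proposition}
\begin{proof}
Call a function \emph{controlled} if it is $L$-continuous for a constant $L$ independent of $r$. For $m=1$ the group $U_1$ is trivial, and we send the two points of $S^0$ to $1$ and $c_1^r$.

Suppose $(p,u)$ has been constructed on $S^{m-1}$. Write $q(z)=p(-z)$ and $c=c_{m+1}$. For $v=(y,u)\in U_{m+1}$, the basis defining $\delta_v$ consists of the basis defining $\delta_u$ together with $v(c)=y^{-1}cy$. Hence $\delta_v$ restricts to $\delta_u$ on $R_m$. Since $c^jy=y\,v(c)^j$, for all $j\ge0$ and $y'\in R_m$ we have
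\begin{equation}\label{eq:ray}
\begin{gathered}
\delta_v(c^jy,c^{j+1}y)=1,\qquad\delta_v(c^jy,c^jy')=\delta_u(y,y'),\\
\delta_v(c^jy,y')=j+\delta_u(y,y').
\end{gathered}
\end{equation}

We now define functions $v$, $p'$ and $q'$ on the closed upper hemisphere of $S^m$, with values in $U_{m+1}$, $R_{m+1}$ and $R_{m+1}$. Starting at the equator, divide the hemisphere into two collars $S^{m-1}\times[0,1]$ followed by a disc.

On the first collar, apply Lemma \ref{lem:extension} to find $y(z,t)\in R_m$ with $y(z,0)=1$ and $y(z,1)=p(z)$, so that $(y(z,t),u(z))$ is controlled. Set
\[
v=(y(z,t),u(z)),\qquad p'=p(z),\qquad q'=q(z).
\]
On the second collar, set
\[
v=(p(z),u(z)),\qquad p'=c^{\lfloor rt\rfloor}p(z),\qquad q'=q(z).
\]
On the disc, first extend $u:S^{m-1}\to U_m$ to a controlled function $\tilde u$. This is done by applying Lemma \ref{lem:extension} to the coordinates $y_2,\dots,y_m$ in turn. Applying the lemma twice more, extend $p$ and $q$ to functions $\tilde p$ and $\tilde q$ with values in $R_m$, so that $(\tilde p,\tilde u)$ and $(\tilde q,\tilde u)$ are controlled. Set
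\[
v=(\tilde p,\tilde u),\qquad p'=c^r\tilde p,\qquad q'=\tilde q.
\]

These definitions agree where the pieces meet. The first two formulas in \eqref{eq:ray} show that $(p',v)$ and $(q',v)$ are controlled functions to $\Pi_{m+1}$. The third shows that $\delta_v(p',q')\ge r$ everywhere: on the collars this is because $\delta_u(p,q)\ge r$, and on the disc it is because $j=r$.

For $z$ in the upper hemisphere, send $z$ to $(p'(z),v(z))$ and $-z$ to $(q'(z),v(z))$. On the equator we have $v(-z)=v(z)$ and $q'(z)=p'(-z)$, so this is well defined. It is the required function on $S^m$.
\end{proof}

\section{Obstructing coherent realizations}\label{sec:obstruction}

In this section $W$ is either $M_n^\nu$ with $\nu\ge3$, or $V_n^{\nu+1}$ with $\nu\ge2$. We uniformize $W$ by a classical Schottky group on $S^\nu$. In the first case $\Omega$ is the universal cover $\widetilde W$, and in the second it is $\partial\widetilde W$.

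\subsection{The cocycle at infinity}

\begin{lemma}\label{lem:cocycle}
Suppose $G\le\Out(F)$ has a coherent realization on $W$, and let $\widehat G$ act on $EG$ through $G$. Then there are homeomorphisms $\alpha(g,b)$ of $S^\nu$, for $g\in\widehat G$ and $b\in EG$, with the following properties.
\begin{enumerate}
\item[(a)] For each $g$, the point $\alpha(g,b)y$ depends continuously on $(b,y)$.
\item[(b)] $\alpha(gg',b)=\alpha(g,g'b)\,\alpha(g',b)$, and $\alpha(f,b)=f$ for $f\in F$.
\item[(c)] $\alpha(g,b)$ preserves $\Omega$, and acts on $\partial F$ by the boundary map of $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E\to BG$ be the bundle. Then $\pi_1(E)$ is an extension of $G$ by $F$. As $F$ has trivial center, conjugation identifies $\pi_1(E)$ with $\widehat G$. The pullback of $E$ to the contractible complex $EG$ is trivial. Thus the universal cover of $E$ is $EG\times\widetilde W$, with $F$ acting on the second factor. The deck transformations have the form
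\[
g(b,y)=(gb,\alpha(g,b)y).
\]
This defines $\alpha(g,b)$ on $\Omega$, where it satisfies (a) and (b). In particular $\alpha(g,b)(fy)=g(f)\,\alpha(g,b)y$ for $f\in F$. Extend $\alpha(g,b)$ over $\partial F$ by the boundary map of $g$.

It remains to check (a) at points $\zeta\in\partial F$, and we may restrict $b$ to a finite subcomplex. Write a sequence in $\Omega$ converging to $\zeta$ as $f_ky_k$, with the $y_k$ in a compact fundamental domain and $f_k\to\zeta$. Then $\alpha(g,b_k)(f_ky_k)=g(f_k)\,\alpha(g,b_k)y_k$, and the points $\alpha(g,b_k)y_k$ lie in a compact subset of $\Omega$. By Fact \ref{fact:schottky}(a), the sequence converges to $g(\zeta)$.
\end{proof}

\subsection{The Borsuk--Ulam obstruction}

\begin{definition}
A subgroup $G\le\Out(F)$ is \emph{$m$-triangular} if there are an embedding $R_m\le F$ and a homomorphism $\theta:U_m\to\widehat G$ so that $\theta(u)$ restricts to $u$ on $R_m$ for all $u\in U_m$.
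\end{definition}

\begin{theorem}\label{thm:obstruction}
If an $m$-triangular subgroup of $\Out(F)$ has a coherent realization on $W$, then $m\le\nu+1$.
\end{theorem}
\begin{proof}
Let $G$ be the subgroup and let $\alpha$ be as in Lemma \ref{lem:cocycle}. We will construct a continuous map $\psi:S^{m-1}\to S^\nu\subset\R^{\nu+1}$ with $\psi(z)\ne\psi(-z)$ for all $z$. The Borsuk--Ulam theorem then gives $m-1<\nu+1$.

We begin by fixing constants. The formula $\Theta(p,u)=p\,\theta(u)$ defines a homomorphism $\Theta:\Pi_m\to\widehat G$. Let $L$ be given by Proposition \ref{prop:spheres}, and let $\Sigma\subset\widehat G$ be the $\Theta$-image of the ball of radius $L$ about the identity. Let $K_{-1}$ be a vertex of $EG$. For $0\le j\le m-1$, choose a finite subcomplex $K_j'\supset K_{j-1}$ in which $K_{j-1}$ is null-homotopic, and let $K_j=\Sigma K_j'$. Put $K=K_{m-1}$ and
\[
\mathcal A=\{\alpha(s,b)\mid s\in\Sigma,\ b\in K\}.
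\]
By Lemma \ref{lem:cocycle}, the family $\mathcal A$ is uniformly equicontinuous, and $\Omega_0=\mathcal Ay_0$ is a compact subset of $\Omega$ containing $y_0$. Choose
\[
1=\epsilon_{-1}>\epsilon_0>\dots>\epsilon_{m-1}=\epsilon>0
\]
so that every element of $\mathcal A$ sends points at distance less than $\epsilon_j$ to points at distance less than $\epsilon_{j-1}/2$.

Only now do we choose $r$. By Fact \ref{fact:schottky}, we can take $r$ so large that every $f\in R_m$ of length at least $r$ in the generators $c_i$ has $\diam(f\Omega_0)<\epsilon/2$ and satisfies the conclusion of Fact \ref{fact:schottky}(b). Let $(p,u)$ be the function from Proposition \ref{prop:spheres}, and set
\[
g(z)=\Theta(p(z),u(z)),\qquad f(z)=g(z)^{-1}g(-z)=u(z)^{-1}\big(p(z)^{-1}p(-z)\big).
\]
Then $f(z)\in R_m$ has length at least $r$, and $f(-z)=f(z)^{-1}$. The elements $g(z)$ and $g(-z)$ act in the same way on $EG$.

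Fix a triangulation of $S^{m-1}$ which is invariant under the antipodal map, and call a collection of points \emph{close} if they lie in a common closed simplex. We take the triangulation so fine that no simplex meets its antipode, and $g(w')^{-1}g(w)\in\Sigma$ whenever $w$ and $w'$ are close.

\begin{claim}
There is a continuous map $\beta:S^{m-1}\to EG$ with $\beta(-z)=\beta(z)$, so that $g(w)^{-1}\beta(z)\in K$ whenever $w$ and $z$ are close.
\end{claim}
\begin{proof}[Proof of Claim]
We arrange by induction that $g(w)^{-1}\beta(z)\in K_j$ when $z$ lies in the $j$-skeleton and $w$ is close to $z$. Given a $j$-simplex $\sigma$, pick $w_0\in\sigma$. The map $g(w_0)^{-1}\beta$ sends $\partial\sigma$ into $K_{j-1}$, so it extends to a map $\sigma\to K_j'$. This defines $\beta$ on $\sigma$, and we define it on $-\sigma$ by symmetry. If $w$ is close to an interior point $z$ of $\sigma$, then it is close to $w_0$. Hence $g(w)^{-1}\beta(z)\in\Sigma K_j'=K_j$.
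\end{proof}

For close points $w$ and $z$, consider the homeomorphism
\[
h_{w,z}=\alpha(g(w)^{-1},\beta(z)).
\]
For fixed $w$ it depends continuously on $z$. We think of it as a coordinate system on $S^\nu$, with a marked point $f(w)y_0$. The next claim says that changes of coordinates nearly preserve the marked point.

\begin{claim}\label{claim:transition}
If $w$, $w'$ and $z$ are close, then $h=h_{w',z}h_{w,z}^{-1}$ lies in $\mathcal A$, and
\[
\dist\big(h(f(w)y_0),\,f(w')y_0\big)<\epsilon/2.
\]
\end{claim}
\begin{proof}[Proof of Claim]
Let $b=g(w)^{-1}\beta(z)\in K$, and let $s=g(w')^{-1}g(w)$ and $s'=g(-w')^{-1}g(-w)$. Both $s$ and $s'$ lie in $\Sigma$. By Lemma \ref{lem:cocycle}(b), $h=\alpha(s,b)\in\mathcal A$. In $\widehat G$ we have $s\,f(w)=f(w')\,s'$, so
\[
h(f(w)y_0)=\alpha(s\,f(w),b)\,y_0=f(w')\,\alpha(s',b)\,y_0\in f(w')\Omega_0.
\]
This set contains $f(w')y_0$ and has diameter less than $\epsilon/2$.
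\end{proof}

We now build $\psi$ by induction on skeleta, so that
\begin{equation}\label{eq:avoid}
\dist\big(h_{w,z}\psi(z),\,f(w)y_0\big)\ge\epsilon_j
\end{equation}
whenever $z$ lies in the $j$-skeleton and $w$ is close to $z$. Given a $j$-simplex $\sigma$, pick $w_0\in\sigma$. The map $z\mapsto h_{w_0,z}\psi(z)$ sends $\partial\sigma$ into the complement of the open $\epsilon_{j-1}$-ball about $f(w_0)y_0$. This complement is a closed round ball, so the map extends over $\sigma$ with values in it. Applying $h_{w_0,z}^{-1}$ defines $\psi$ on $\sigma$.

Suppose \eqref{eq:avoid} fails for an interior point $z$ of $\sigma$ and some $w$ close to $z$. The three points $w$, $w_0$ and $z$ are close. Applying $h_{w_0,z}h_{w,z}^{-1}$ and using Claim \ref{claim:transition} gives
\[
\dist\big(h_{w_0,z}\psi(z),\,f(w_0)y_0\big)<\epsilon_{j-1}/2+\epsilon/2<\epsilon_{j-1},
\]
contrary to the construction. This completes the induction.

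Finally, suppose $\psi(z)=\psi(-z)$. Write $f=f(z)$ and $y=h_{z,z}\psi(z)$. As $\beta(-z)=\beta(z)$ and $g(-z)^{-1}=f^{-1}g(z)^{-1}$, we have $h_{-z,-z}=f^{-1}h_{z,z}$. Thus \eqref{eq:avoid} at $z$ and at $-z$ gives
\[
\dist(y,fy_0)\ge\epsilon\qquad\text{and}\qquad\dist(f^{-1}y,f^{-1}y_0)\ge\epsilon.
\]
This contradicts the choice of $r$.
\end{proof}

\subsection{Orientations}

In the smallest possible dimension, the torsion of $\Out(F)$ forces the bundle to be nonorientable.

\begin{proposition}\label{prop:orientation}
If $\nu=n-1$, then no coherent realization of $\Out(F)$ on $W$ is orientable.
\end{proposition}
\begin{proof}
We use cohomology with $\Z/2$ coefficients. Let $A\cong(\Z/2)^n\le\Aut(F)$ be generated by the inversions of the basis elements. It injects into $G=\Out(F)$, so $B=EG/A$ is a classifying space for $A$. Thus $H^*(B)$ is a polynomial ring on classes $\chi_1,\dots,\chi_n$, where $\chi_i$ records whether $x_i$ is inverted.

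The cocycle $\alpha$ defines a sphere bundle $(EG\times S^\nu)/A\to B$. Let $C\to B$ be the bundle of unordered pairs of distinct points in its fibers, and let $\omega\in H^1(C)$ classify the double cover by ordered pairs. The space of ordered pairs of distinct points in $S^\nu$ is equivariantly homotopy equivalent to $S^\nu$ with the antipodal map. By the Leray--Hirsch theorem, $H^*(C)$ is a free $H^*(B)$-module on $1,\omega,\dots,\omega^{n-1}$, and so there is a relation
\[
\omega^n+a_1\omega^{n-1}+\dots+a_n=0,\qquad a_j\in H^j(B).
\]
By Lemma \ref{lem:cocycle}(c), the $A$-invariant pair $\{x_i^{+\infty},x_i^{-\infty}\}\subset\partial F$ defines a section of $C$, which pulls $\omega$ back to $\chi_i$. Hence $\chi_1,\dots,\chi_n$ are the roots of this polynomial, and $a_1=\chi_1+\dots+\chi_n\ne0$.

Pull everything back to a loop in $B$ on which $a_1$ is nonzero. Over this loop, $\omega^n=a_1\omega^{n-1}\ne0$. Suppose the monodromy preserves the orientation of $S^\nu$. Then its action on ordered pairs corresponds to an odd self-map of $S^\nu$ of degree one. Odd self-maps of a sphere with the same degree are equivariantly homotopic, by the equivariant Hopf theorem \cite[Section II.4]{tD}. Thus over the loop, $C$ is homotopy equivalent to $S^1\times\R P^{n-1}$ with $\omega$ pulled back from the second factor. This gives $\omega^n=0$, a contradiction. So the monodromy reverses the orientation of $S^\nu$, and hence that of $W$.
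\end{proof}

\section{Proofs of the main results and applications}\label{sec:proofs}

\subsection{Finding triangular subgroups}

\begin{lemma}\label{lem:triangular}
A subgroup $G\le\Out(F)$ is $n$-triangular in each of the following cases.
\begin{enumerate}
\item[(a)] It contains a finite index subgroup of the basis-conjugating subgroup.
\item[(b)] We have $n\ge3$, and $G$ contains the normal closure of the class of some $T_w$ with $w\ne1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Choose $N\geq 1$ so that $\widehat G$ contains the $N$th power of each automorphism which conjugates one basis element by another and fixes the rest. Put $c_k=x_k^N$. For $u\in U_n$, let $\theta(u)$ fix $x_1$ and send $x_k$ to $y_k^{-1}x_ky_k$, where $y_k=y_k(u)$. This automorphism restricts to $u$ on $R_n$, and $\theta$ is a homomorphism by \eqref{eq:product}. It sends the elementary automorphisms into $\widehat G$ by the choice of $N$.

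(b) Let $c_1=w$, let $c_2$ be a conjugate of $w$ in $J=\langle x_1,x_2\rangle$ which does not commute with $w$, and let $c_k=x_kwx_k^{-1}$ for $k\ge3$. The subgroups $J$ and $x_kJx_k^{-1}$, $k\geq 3$, generate their free product, so $c_1,\dots,c_n$ freely generate a subgroup $R_n$. For $u\in U_n$, define
\[
\theta(u):\qquad x_i\mapsto y_2^{-1}x_iy_2\quad(i=1,2),\qquad x_k\mapsto y_k^{-1}x_ky_2\quad(k\ge3).
\]
This is an automorphism, as $y_2\in J$ and $y_k\in\langle x_1,\dots,x_{k-1}\rangle$ for $k\ge3$. Since $y_2$ is a power of $w$, it restricts to $u$ on $R_n$. Again $\theta$ is a homomorphism by \eqref{eq:product}.

It remains to consider the elementary automorphisms. The one with $y_k=c_i$ and $k\ge3$ is sent to $x_k\mapsto c_i^{-1}x_k$. Write $c_i=vwv^{-1}$ with $v\in\langle x_1,\dots,x_{k-1}\rangle$. Conjugating by $x_k\mapsto vx_k$ and by a permutation of the basis shows that this automorphism is conjugate to $T_w^{-1}$. The one with $y_2=c_1$ is sent, up to an inner automorphism, to the product of the maps $x_k\mapsto wx_k$ for $k\ge3$. Each of these is conjugate to $T_w$. Thus $\theta(U_n)\le\widehat G$.
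\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:double}, \ref{thm:handlebody} and \ref{thm:subgroups}]
If $d\ge n$, Proposition \ref{prop:existence} gives a smooth coherent realization of $\Out(F)$ on $V_n^d$, which is oriented when $d\ge n+1$. If $d\ge n-1$, we apply it to $V_n^{d+1}$ and pass to the bundle of boundaries. As $d\ge3$, the inclusion $M_n^d\to V_n^{d+1}$ is an isomorphism on fundamental groups. We obtain a smooth coherent realization on $M_n^d$, which is oriented when $d\ge n$. These realizations pull back to every subgroup.

Conversely, finite index subgroups and the subgroups in Theorem \ref{thm:subgroups} are $n$-triangular by Lemma \ref{lem:triangular}. By Theorem \ref{thm:obstruction}, a coherent realization of one of them on $M_n^d$ forces $n\le d+1$, and one on $V_n^d$ forces $n\le d$. When equality holds, Proposition \ref{prop:orientation} rules out an oriented realization of $\Out(F)$.
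\end{proof}

\subsection{Group actions and fiber smoothing}\label{subsec:apps}

\begin{corollary}\label{cor:actions}
Let $d\ge3$ and $n\ge d+2$. Then $\Homeo(M_n^d)\to\Out(F_n)$ has no section over a finite index subgroup, or over any subgroup as in Theorem \ref{thm:subgroups}.
\end{corollary}
\begin{proof}
A section over $G$ would give the coherent realization $(EG\times M_n^d)/G\to BG$.
\end{proof}

We can also phrase the three-dimensional case in terms of the mapping class group.

\begin{corollary}
For $n\geq 2$, the map $B\Diff^+(M_n)\to B\Map(M_n)$ has a section up to homotopy over some finite index subgroup if and only if $n\le4$.
\end{corollary}
\begin{proof}
If $n\le4$, restrict the bundle from Theorem \ref{thm:double} to the subgroup of index at most two which preserves orientation. The monodromy embeds this subgroup in $\Map(M_n)$, and the image has finite index by Laudenbach's theorem \cite{Lau}. Conversely, by the splitting in \cite{BBP}, every finite index subgroup of $\Map(M_n)$ contains a subgroup which maps isomorphically onto a finite index subgroup of $\Out(F_n)$. Now apply Theorem \ref{thm:double}.
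\end{proof}

\begin{corollary}\label{cor:smoothing}
Let $n\ge3$. Every fibration over a connected CW complex with fiber homotopy equivalent to a wedge of $n$ circles is fiber homotopy equivalent to a smooth bundle with fiber $V_n^n$. There is such a fibration over a finite complex which is not equivalent to any bundle with fiber $V_n^d$ for $3\le d<n$.
\end{corollary}
\begin{proof}
As $F$ has trivial center, the components of the space of self homotopy equivalences of a wedge of $n$ circles are weakly contractible \cite{Got}. Thus these fibrations are classified by $B\Out(F)$, and the bundle from Proposition \ref{prop:existence} is a model for the universal one. For the second statement, take the universal fibration over $X/G$, where $G\le\Out(F)$ is torsion-free of finite index, and apply Theorem \ref{thm:handlebody}.
\end{proof}

Finally, the components of $\Diff(V_n^3)$ are contractible for $n\ge2$ \cite{EE}\cite{Hat76}\cite{Hat83}. Hence $G$ has a smooth coherent realization on $V_n^3$ exactly when it lifts to the extended handlebody group $\pi_0\Diff(V_n^3)$. The case $d=3$ of our results therefore extends Hensel's theorem \cite{Hen} to all the subgroups in Theorem \ref{thm:subgroups}, and shows that his hypothesis $n\ge4$ is necessary.

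\subsection{Further questions}

The bundles of Section \ref{sec:bundle} come from a varying family of hyperbolic structures, and we have no reason to think that they are flat. For group actions on $M_n$, our results leave the following open.

\begin{question}
For $n=3$ or $n=4$, does some finite index subgroup of $\Out(F_n)$ lift to $\Homeo(M_n)$?
\end{question}

The proof of Theorem \ref{thm:obstruction} uses the fact that adding the ends to $\Omega$ produces a sphere. It would be interesting to know if the bound depends on this.

\begin{question}
Let $W$ be any closed manifold with fundamental group $F_n$. If a finite index subgroup of $\Out(F_n)$ has a coherent realization on $W$, must $\dim W\ge n-1$?
\end{question}

\end{document}
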